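\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\supp}{\operatorname{supp}}

\title{Critical blowup stability for wave maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the explicit self-similar wave map from $\R^{1+d}$ to $\mathbb S^d$, $d\geq3$. We prove that its blowup is stable, with no symmetry assumption, in the scaling-critical Besov space $B^{d/2}_{2,1}\times B^{d/2-1}_{2,1}$. This is sharp: for $q>1$, and in particular in the critical Sobolev space, arbitrarily small perturbations in $B^{d/2}_{2,q}\times B^{d/2-1}_{2,q}$ can boost and rotate the blowup profile by a fixed amount. For corotational data we prove stability in the critical Sobolev space in all dimensions $d\geq3$.
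\end{abstract}
\maketitle

\section{Introduction}

Let $d\geq3$, $\Box=\partial_t^2-\Delta$, and $Q(f,g)=\partial_tf\cdot\partial_tg-\sum_i\partial_if\cdot\partial_ig$. A map $U$ from a region of $\R^{1+d}$ to $\mathbb S^d\subset\R^{d+1}$ is a \emph{wave map} if
\begin{equation}\label{wm}
\Box U+Q(U,U)U=0.
\end{equation}
We write $U[t]=(U(t,.),\partial_tU(t,.))$. By \emph{data} we mean a smooth pair $(F,G)$ with $|F|=1$ and $F\cdot G=0$. Eq.~\eqref{wm} has the self-similar solution \cite{Sha,TS,BB}
\[
U_*(t,x)=F_0\Big(\frac{x}{1-t}\Big),\qquad F_0(y)=\frac1{d-2+|y|^2}\begin{pmatrix}2\sqrt{d-2}\,y\\ d-2-|y|^2\end{pmatrix},
\]
whose gradient blows up at $(1,0)$. For $d=4$, Donninger and Wallauch \cite{DW1} showed that this blowup is stable under corotational perturbations that are small in the critical space $H^{d/2}\times H^{d/2-1}$. They expected a similar statement for general data. We determine, in every dimension, for which critical Besov norms such a statement is true.

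The symmetries of Eq.~\eqref{wm} turn $U_*$ into a family. For small $\theta=(\beta,A)\in\R^d\times\mathfrak{so}(d+1)\cong\R^m$, let $\Lambda_\beta$ be the Lorentz boost with rapidity vector $\beta$. Define $F_\theta$ by $F_\theta(x/|t|)=e^AF_0(x'/|t'|)$, where $t<0$ and $(t',x')=\Lambda_\beta(t,x)$. Then $U_\theta^{T,X}(t,x)=F_\theta(\frac{x-X}{T-t})$ is a wave map on the cone
\[
\mc C_{T,X}=\{(t,x):0\leq t<T,\ |x-X|\leq T-t\}.
\]
Let $\B_R(X)$ be the open ball of radius $R$ about $X$, and put $\B_R=\B_R(0)$ and $\B=\B_1$. For a map $U$ on $\mc C_{T,X}$ we define the rescaled state
\[
U^\sharp(t)(y)=\big(U,(T-t)\partial_tU\big)(t,X+(T-t)y),\qquad y\in\B.
\]
For $U_\theta^{T,X}$ it equals $\mb F_\theta=(F_\theta,y\cdot\nabla F_\theta)$. Finally, we set
\[
\Bc_q=B^{d/2}_{2,q}\times B^{d/2-1}_{2,q},\qquad\text{so that}\qquad \Bc_2=H^{d/2}\times H^{d/2-1}.
\]

\begin{thm}\label{main}
Let $d\geq3$. There are $\delta_0,M>0$ with the following property. Let $0<\delta<\delta_0$ and let $(F,G)$ be data on $\overline{\B_{1+\delta}}$ with
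\[
\|(F,G)-U_*[0]\|_{\Bc_1(\B_{1+\delta})}\leq\delta/M.
\]
Then there are $T,X,\theta_\infty$ with $|T-1|+|X|+|\theta_\infty|\leq\delta$ and a unique smooth wave map $U$ on $\mc C_{T,X}$ with $U[0]=(F,G)$. It satisfies
\[
\sup_{0\leq t<T}\|U^\sharp(t)-\mb F_{\theta_\infty}\|_{\Bc_1(\B)}\leq\delta,\qquad \lim_{t\to T}\|U^\sharp(t)-\mb F_{\theta_\infty}\|_{\Bc_1(\B)}=0.
\]
Moreover, there is a $C^1$ curve $\theta:[0,T)\to\R^m$ of length at most $\delta$ and with limit $\theta_\infty$ such that
\[
\big\|\nabla U-\nabla U^{T,X}_{\theta(t)}\big\|_{L^p_tL^r_x(\mc C_{T,X})}\leq\delta,\qquad \frac1p+\frac dr=1,
\]
for $p\in[2,\infty]$ if $d\geq4$, and for $p\in[4,\infty]$ if $d=3$.
\end{thm}

\begin{thm}\label{sharp}
Let $d\geq3$. There is an $\varepsilon_0>0$ such that for every $\theta$ with $|\theta|\leq\varepsilon_0$ there are data $(F^N,G^N)$ on $\R^d$, $N\in\mathbb N$, with the following properties.
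\begin{enumerate}
\item $(F^N,G^N)\to U_*[0]$ in $\Bc_q(\B_2)$ for all $q>1$, and $F^N\to F_0$ uniformly on $\B_2$.
\item The solution $U_N$ is smooth on a cone $\mc C_{T_N,X_N}$ with $|T_N-1|+|X_N|\lesssim\varepsilon_0$, and $U_N^\sharp(t)\to\mb F_\theta$ in $\Bc_1(\B)$ as $t\to T_N$.
\end{enumerate}
Theorem \ref{main} becomes false if the data are measured in $\Bc_q$ with $q>1$. This remains so if its estimates are weakened to $\sup_t\|U(t,X+(T-t)\,.)-F_0\|_{L^2(\B)}\lesssim\delta$.
\end{thm}

Put $\Exp(w)=(\frac{\sin|w|}{|w|}w,\cos|w|)$ for $w\in\R^d$. Data are \emph{corotational} if $F=\Exp(xf)$ and $G=d\Exp(xf)(xg)$ with smooth radial functions $f$ and $g$.

\begin{thm}\label{corot}
Let $d\geq3$. There are $\delta_0,M>0$ with the following property. If $0<\delta<\delta_0$ and $(F,G)$ are corotational data on $\overline{\B_{1+\delta}}$ with
\[
\|(F,G)-U_*[0]\|_{H^{d/2}\times H^{d/2-1}(\B_{1+\delta})}\leq\delta/M,
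\]
then there are a $T\in[1-\delta,1+\delta]$ and a unique smooth wave map $U$ on $\mc C_{T,0}$ with $U[0]=(F,G)$. The norm $\|U^\sharp(t)-\mb F_0\|_{\Bc_2(\B)}$ is at most $\delta$ and tends to $0$ as $t\to T$. Furthermore,
\[
\int_0^T\big\||.|^{-\frac{d+1}{d+2}}(U-U_0^{T,0})(t,.)\big\|_{L^{2d+4}(\B_{T-t})}^2dt\leq\delta^2
\]
and, for $d\geq4$ and $r=\frac23(d+2)$,
\[
\int_0^T\big\||.|^{\frac2r-1}\nabla(U-U_0^{T,0})(t,.)\big\|_{L^r(\B_{T-t})}^2dt\leq\delta^2.
\]
\end{thm}

\subsection{Discussion}

\subsubsection{Stability of blowup} For $p<\infty$ the $L^p_tL^r_x(\mc C_{T,X})$ norm of $\nabla U^{T,X}_\theta$ is infinite, since its $p$-th power is comparable to $\int_0^T(T-t)^{-1}dt$. Thus the error in Theorem \ref{main} is small in norms in which the profile diverges.

\subsubsection{Optimality} The space $\Bc_1$ has the critical scaling and contains $H^s\times H^{s-1}$ for every $s>\frac d2$. By Theorem \ref{sharp}, stability in $\Bc_q$ holds if and only if $q=1$. An incoming wave of frequency $2^k$ and critical size $c_k$ can focus at the blowup point and change $\theta$ by an amount comparable to $c_k$. These changes add up in $\ell^1$, whereas the Sobolev norm controls them only in $\ell^2$.

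\subsubsection{Symmetry} Corotational maps cannot excite the parameter $\theta$, and this is why Theorem \ref{corot} holds in $\Bc_2$. For $d=4$ its two Strichartz estimates are those of \cite[Theorem 1.1]{DW1}.

\subsubsection{What is not proved} All statements concern the backward lightcone. Theorem \ref{sharp} excludes stability with nearby parameters in the critical Sobolev space. It does not decide whether general $\Bc_2$-small perturbations still blow up self-similarly, with parameters that are not controlled.

\subsection{Related results}
In the corotational class, stability above the critical regularity is known for all $d\geq3$, see \cite{Don11,CDG,ChDG,Glo,DO}. At the critical regularity it was known for $d=4$ \cite{DW1} and $d=3$ \cite{DW2}. Those proofs use Strichartz estimates in similarity coordinates, which were introduced in \cite{Don17} and extended in \cite{Wal}. They are obtained by ODE methods and are confined to radial functions. A related result for the forward evolution is \cite{SSW}.

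Without symmetry, mode stability is due to Weissenbacher, Koch, and Donninger \cite{WKD} for $d=3$, and to Donninger and Moscatelli \cite{DM2} for $d\geq4$. The closest earlier result to Theorem \ref{main} is that of Donninger and Moscatelli \cite{DM1}. They prove nonlinear stability, with a rate, in $H^k\times H^{k-1}$ for $k\geq k_0(d)$, where $k_0(d)$ grows like $d^{3/2}$. We use their linear result as an input.

The small-data theory in the critical Besov space is due to Tataru \cite{Tat}, and we use the version of Candy and Herr \cite{CH}. We also use Tao's regularity theorem \cite{Tao}.

\subsection{Outline of the proof}

\subsubsection{The linearized flow} The linearized operator differs from $\Box$ by a large first order term, which is a combination of Lorentz boosts. Boosts of a free wave obey a weighted spacetime estimate (Lemma \ref{boost}), so this term does not concentrate near the boundary of the cone. Sources that stay away from the boundary produce responses that converge exponentially (Lemma \ref{exit}). These two facts place the linearized flow in the space of \cite{CH}. Deriving dispersive bounds from a weighted $L^2$ estimate in this way follows an idea of Rodnianski and Schlag \cite{RS}.

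\subsubsection{The nonlinear problem} We let $\theta$ depend on time, in the spirit of \cite{MZ}, and apply the inverse function theorem. As in \cite{Don17,DW1}, the blowup point is selected by Brouwer's theorem.

\subsubsection{Sharpness} The product of a symmetry mode with the fundamental solution of $\Box$ solves the linearized equation. This gives a Kirchhoff formula for the final value of $\theta$, which we evaluate on focusing waves.

\section{Semigroup theory}\label{sec:semi}

Function spaces on balls carry the restriction norm, and we fix a universal extension operator. We use without comment the standard facts (see \cite{BCD}) that $B^{d/2}_{2,1}\subset C^0$, and that $B^{d/2}_{2,q}\cap L^\infty$ is an algebra on which smooth functions act by composition. Its elements multiply $B^s_{2,q'}$ for $0<s<\frac d2$ and all $q'$.

\subsection{The linearized equation}
Until Section \ref{sec:main} the blowup point is the origin. We work on
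\[
\mc C=\{-1\leq t<0,\ |x|\leq|t|\},\qquad \tau=-\log|t|,\quad y=x/|t|,
\]
and put $I_n=[n\log2,(n+1)\log2]$ for $n\geq0$. The \emph{state} of a function $w$ on $\mc C$ is $\mb w(\tau)=(w,|t|\partial_tw)$, regarded as a function of $y\in\B$. Let $\Hc^s=H^s\times H^{s-1}(\B)$. The boosts $K_i=t\partial_i+x_i\partial_t$ act by $K_iw=-\partial_{y_i}\mb w_1+y_i\mb w_2$, and
\begin{equation}\label{QK}
Q(a(y),w)=t^{-2}\sum_i(\partial_ia)(y)K_iw .
\end{equation}

In the stereographic chart $U=\Psi(u)=(2u,1-|u|^2)/(1+|u|^2)$, Eq.~\eqref{wm} reads
\[
\mc E(u):=\Box u+\Gamma(u)Q(u,u)=0,
\]
where the Christoffel symbols $\Gamma$ are polynomials divided by $1+|u|^2$. The profiles become $u_\theta(y)$, analytic in $(\theta,y)$, with $u_*:=u_0=y/\sqrt{d-2}$. By \eqref{QK}, the linearization of $\mc E$ at $u_*$ is
\[
\mc L=\Box+t^{-2}\Big(\sum_ia_i(y)K_i+a_0(y)\Big)
\]
with smooth matrices $a_i$. It is also the Jacobi operator. That is, $\mc L$ equals $D^\mu D_\mu$ plus a symmetric potential, where $D$ is the pull-back of the Levi-Civita connection by $u_*$.

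The symmetries give solutions $Z_a=\partial_{\theta_a}u_\theta|_{\theta=0}$ and $Y_\mu=\partial_\mu u_*$ of $\mc Lw=0$. Their states are $\mb Z_a$ and $e^\tau\mb Y_\mu$, with $\mb Z_a$ and $\mb Y_\mu$ independent of $\tau$. We write $\xi Z=\sum\xi_aZ_a$ and $\zeta Y=\sum\zeta_\mu Y_\mu$. After an invertible linear change of parameters,
\begin{equation}\label{modes}
\xi Z=\Omega y+(1-|u_*|^2)\gamma+2(\gamma\cdot u_*)u_*+\beta-(\beta\cdot y)y,\qquad \Omega\in\mathfrak{so}(d),\ \beta,\gamma\in\R^d .
\end{equation}
Let $\mb S(\tau)$ be the semigroup $\mb w(0)\mapsto\mb w(\tau)$ of $\mc Lw=0$. It is defined on $\Hc^s$, $s\geq1$, by energy estimates and interpolation. A source $t^{-2}h$ enters Duhamel's formula as $(0,h)$. The following is the linear stability result of \cite{DM1}, which rests on \cite{WKD,DM2}.

\begin{thm}[Donninger--Moscatelli]\label{DM}
For every sufficiently large integer $k$ there are $\omega_0>0$ and bounded projections $\mb P_0,\mb P_1$ on $\Hc^k$, with ranges $\operatorname{span}\{\mb Z_a\}$ and $\operatorname{span}\{\mb Y_\mu\}$, such that
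\[
\mb R(\tau):=\mb S(\tau)-e^\tau\mb P_1-\mb P_0\qquad\text{satisfies}\qquad\|\mb R(\tau)\|_{\Hc^k\to\Hc^k}\lesssim e^{-\omega_0\tau}.
\]
\end{thm}

We only need this bound from $\Hc^k$ to $\Hc^{d+1}$. In that form it also holds with $\Box$ in place of $\mc L$. Indeed, a free wave with data in $\Hc^k$ has many bounded derivatives up to the tip, so we can take $\mb P_1=0$, $\mb P_0\mb w(0)=(w(0,0),0)$, and constants for the $Z_a$. \emph{The rest of this section and Proposition \ref{resp} apply to both operators.}

\subsection{Bounds near the critical regularity}
Let $0<\sigma\leq\frac14$ and $s_\pm=\frac d2\pm\sigma$. Implicit constants may depend on $\sigma$.

\begin{lem}\label{crude}
$\mb P_1$ extends to $\Hc^{s_-}$ and $\mb P_0$ extends to $\Hc^{(d+1)/2}$. There is an $\omega\in(0,1)$, independent of $\sigma$, such that
\[
\|\mb S(\tau)-e^\tau\mb P_1\|_{\Hc^{s_\pm}\to\Hc^{s_\pm}}\lesssim e^{2\sigma\tau},\qquad \|\mb R(\tau)\|_{\Hc^s\to\Hc^s}\lesssim e^{-\omega\tau}\quad\text{for }\tfrac{d+1}2\leq s\leq d+1.
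\]
\end{lem}

\begin{proof}
Let $1\leq l\leq d+1$ be an integer, $\mc Lw=0$, and $W=D_{i_1}\cdots D_{i_{l-1}}w$ with spatial indices. Commuting covariant derivatives shows that $D^\mu D_\mu W$ contains derivatives of $w$ of order at most $l-1$, at most one of them in time. Since $D$ is metric, the energy inequality for $\|DW\|_{L^2(\B_{|t|})}$ has no further terms of top order. After rescaling it gives
\[
\|\mb w(L)\|_{\Hc^l}\leq Ce^{(\frac d2-l)L}\|\mb w(0)\|_{\Hc^l}+C_L\sup_{\tau\leq L}\big(\|\mb w_1(\tau)\|_{H^{l-1}}+\|\mb w_2(\tau)\|_{H^{l-2}}\big),
\]
where $C$ is independent of $L$ and the last summand is absent for $l=1$. By the theorems of Rellich and Arzel\`a--Ascoli, the supremum tends to $0$ when $\mb w(0)\rightharpoonup0$ in $\Hc^l$.

Let $\mb J_\epsilon$ be extension, mollification at scale $\epsilon$, and restriction. If $\mb f_\epsilon$ is bounded in $\Hc^l$, then $(1-\mb J_\epsilon)\mb f_\epsilon\rightharpoonup0$ as $\epsilon\to0$. Hence, for $\epsilon$ small depending on $L$, the operator $\mb A=\mb S(L)(1-\mb J_\epsilon)$ has norm at most $C'e^{(d/2-l)L}$ on each $\Hc^l$, with $C'$ independent of $L$. We interpolate and take $L$ large to get
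\[
\|\mb A\|_{\Hc^s\to\Hc^s}\leq e^{(\frac d2-s+\sigma)L},\qquad1\leq s\leq d+1.
\]
The operator $\mb B=\mb S(L)\mb J_\epsilon$ maps $\Hc^s$ to $\Hc^k$, and
\[
\mb S(nL)=\mb A^n+\sum_{i<n}\mb S((n-1-i)L)\mb B\mb A^i .
\]
Insert Theorem \ref{DM} and sum the geometric series. This proves both bounds at $\tau=nL$, hence for all $\tau$, with $\omega=\frac12\min\{\omega_0,\frac14\}$ and with $\mb P_1,\mb P_0$ replaced by
\[
\sum_{i\geq0}e^{-(i+1)L}\mb P_1\mb B\mb A^i\qquad\text{and}\qquad\sum_{i\geq0}\mb P_0\mb B\mb A^i.
\]
These operators extend $\mb P_1$ and $\mb P_0$, because both pairs are determined by the asymptotics of $\mb S(\tau)$.
\end{proof}

\subsection{Sources away from the boundary}
For $g\in H^{(d-1)/2}(\B)$ and $s\in\{s_-,s_+\}$ we define
\[
[g]_s=\inf\sum_{j\geq0}2^{j/8}\Big(\|g_j\|_{H^{s-1}}+\|g_j'\|_{H^{s-1}}+2^{-j}\|g_j'\|_{H^{(d-1)/2}}\Big).
\]
The infimum is over finite decompositions $g=\sum_j(g_j+g_j')$ in $H^{(d-1)/2}(\B)$ with $\supp g_j\subset\{|y|\leq1-2^{-j}\}$. Note that $\|g\|_{H^{s-1}}\leq[g]_s\lesssim\|g\|_{H^{(d-1)/2}}$.

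\begin{lem}\label{exit}
If $\sigma$ is small enough, then for $s=s_\pm$ and $\mb g=(0,g)$,
\[
\|\mb P_0\mb g\|_{\Hc^s}+e^{2\sigma\tau}\|\mb R(\tau)\mb g\|_{\Hc^s}\lesssim[g]_s .
\]
\end{lem}

\begin{proof}
It suffices to obtain the bound $2^{j/8}$ when $\|g\|_{H^{s-1}}\leq1$ and either $\|g\|_{H^{(d-1)/2}}\leq2^j$ or $\supp g\subset\{|y|\leq1-2^{-j}\}$. Let $\Delta(\tau)$ be the distance in $\Hc^s$ from $\mb S(\tau)\mb g-e^\tau\mb P_1\mb g$ to $\operatorname{span}\{\mb Z_a\}$. Lemma \ref{crude} gives $\Delta(\tau)\lesssim e^{2\sigma\tau}$. We claim that also
\begin{equation}\label{far}
\Delta(\tau)\lesssim2^{Cj}e^{-\omega^2\tau/16},
\end{equation}
with $C\geq1$ depending only on $d$. In the first case this follows from Lemma \ref{crude} on $\Hc^{(d+1)/2}$.

In the second case, extend $g$ by zero and put $\tilde g=(1-\Delta_y)^{-1}g$. Let $\chi$ be a cutoff that equals $1$ near $\supp g$, vanishes for $|y|\geq1-2^{-j-1}$, and satisfies $|\partial^\alpha\chi|\lesssim2^{j|\alpha|}$. Then
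\[
g=\chi\tilde g+\nabla\chi\cdot\nabla\tilde g-\operatorname{div}(\chi\nabla\tilde g).
\]
Define $h_1,\dots,h_d$ by $\sum_l(\delta_{il}-y_iy_l)h_l=\chi\partial_i\tilde g$, and put $h_0=\sum_iy_ih_i$. The functions $h_i$, $\chi\tilde g$, and $\nabla\chi\cdot\nabla\tilde g$ are $O(2^{Cj})$ in $H^s$.

Let $w_i$ solve $\mc Lw_i=0$ with $w_i[-1]=(0,h_i)$, and let $K_0=t\partial_t+x\cdot\nabla$. The equation shows that
\[
(K_iw_i)[-1]=(y_ih_i,-\partial_ih_i+\cdots)\quad(i\geq1),\qquad (K_0w_0)[-1]=(-h_0,y\cdot\nabla h_0+\cdots),
\]
where the dots are smooth multiples of the undifferentiated $h_i$. Hence $w^\flat=\sum_{i=0}^dK_iw_i$ has data $(0,-\operatorname{div}(\chi\nabla\tilde g)+\cdots)$. These differ from $\mb g$ by $O(2^{Cj})$ in $\Hc^{s+1}$.

The field $K_0$ commutes with $t^2\mc L$. For $i\geq1$, the commutator $t^2[\mc L,K_i]$ is a first order operator in $(\tau,y)$ with smooth coefficients depending only on $y$. So $t^2\mc Lw^\flat$ is $O(2^{Cj}e^\tau)$ in $H^s$, and Duhamel's formula gives
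\[
\|\mb S(\tau)\mb g-\mb w^\flat(\tau)\|_{\Hc^{s+1}}\lesssim2^{Cj}e^{2\tau}.
\]
Next, $\mb w^\flat(\tau)$ is obtained from the states $\mb w_i(\tau)$ by a fixed differential operator that maps $\Hc^{s+1}$ to $\Hc^s$. By Lemma \ref{crude}, each $\mb w_i(\tau)$ is a combination of the smooth modes, of size $O(2^{Cj}e^\tau)$, plus $O(2^{Cj}e^{-\omega\tau})$ in $\Hc^{s+1}$. Therefore, for any $\tau_1\geq0$,
\[
\mb S(\tau_1)\mb g=\mb p+\mb q,\qquad\|\mb p\|_{\Hc^s}\lesssim2^{Cj}e^{-\omega\tau_1},\qquad\|\mb q\|_{\Hc^{s+1}}\lesssim2^{Cj}e^{2\tau_1}.
\]
Apply $\mb S(\tau-\tau_1)$, and use the first bound of Lemma \ref{crude} for $\mb p$ and the second for $\mb q$. This yields
\[
\Delta(\tau)\lesssim2^{Cj}\big(e^{2\sigma\tau-\omega\tau_1}+e^{2\tau_1-\omega(\tau-\tau_1)}\big).
\]
For $\tau_1=\omega\tau/8$ and $\sigma\leq\omega^2/32$ we obtain \eqref{far}.

Now take the geometric mean of the two bounds for $\Delta$, with weight $\frac1{8C}$ on \eqref{far}. For small $\sigma$ it gives $\Delta(\tau)\lesssim2^{j/8}e^{-2\sigma\tau}$. Let $\mb z_n$ be the nearest point of $\operatorname{span}\{\mb Z_a\}$ at $\tau=n$. Since $\mb S(\tau)\mb z_n=\mb z_n$, we have $\|\mb z_{n+1}-\mb z_n\|\lesssim2^{j/8}e^{-2\sigma n}$, and $\|\mb z_0\|\lesssim1$. The limit of $\mb z_n$ is $\mb P_0\mb g$, and the lemma follows by summation.
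\end{proof}

From now on $\sigma$ is fixed so that Lemma \ref{exit} holds for both $\mc L$ and $\Box$.

\section{Function spaces and free estimates}

\subsection{The space of Candy and Herr}
A $U^2$ atom is a step function $\sum_i1_{[t_i,t_{i+1})}(t)f_i$ with $\sum_i\|f_i\|_{L^2(\R^d)}^2=1$, and $U^2$ is the corresponding atomic space. With $P_k$ the Littlewood--Paley projection to $|\xi|\simeq2^k$, $k\in\mathbb Z$, put
\[
\|V\|_S=\sum_\pm\big\|e^{\pm it|\nabla|}(V\pm i|\nabla|^{-1}\partial_tV)\big\|_{U^2},\qquad\|V\|_{\mathfrak S}=\sum_k2^{kd/2}\|P_kV\|_S .
\]
Let $\mathfrak S$ be the closure, in this norm, of the functions of finite norm that have finitely many dyadic frequencies, are $C^1$ in $t$ with values in $L^2$, and satisfy $\Box V\in L^1_{\rm loc}L^2$. The norm is invariant under dyadic dilations. We quote \cite[Lemma 2.1 and Theorem 2.2]{CH}, in the summed form of \cite[Section 2.3]{CH}.

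\begin{thm}[Candy--Herr]\label{CH}
Let $\Box^{-1}$ be the forward solution operator with zero data at $t=-1$. Then
\[
\|VW\|_{\mathfrak S}+\|\Box^{-1}(V\Box W)\|_{\mathfrak S}\lesssim\|V\|_{\mathfrak S}\|W\|_{\mathfrak S}.
\]
A free wave with data in $\dot B^{d/2}_{2,1}\times\dot B^{d/2-1}_{2,1}$ agrees for $t\geq-1$ with an element of $\mathfrak S$, whose norm is bounded by a multiple of the norm of the data.
\end{thm}

We need three elementary properties.

First, there is \emph{transference}. An $L^p_t$ estimate, $p\geq2$, for a time-dependent seminorm of $V[t]$ extends from free waves to $S$, since it holds for atoms.

Second, if the $V_n$ are supported in time intervals with bounded overlap, then
\begin{equation}\label{sq}
\Big\|\sum_nV_n\Big\|_S^2\lesssim\sum_n\|V_n\|_S^2.
\end{equation}
It suffices to check this in $U^2$ for finitely many disjoint intervals. If each summand is a multiple of an atom, so is the sum. In general each summand is a convex combination of multiples of atoms, and we average over the product of these convex combinations.

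Third, Duhamel's formula gives $\|P_lW\|_S\lesssim2^{-l}\|P_l\Box W\|_{L^1L^2}$ if $W$ vanishes for large negative $t$. If $W$ is supported in a fixed compact subset of $\R^{1+d}$, then for all $l\in\mathbb Z$ and both signs,
\begin{equation}\label{cpt}
2^{ld/2}\|P_lW\|_S\lesssim2^{\mp\sigma l}\|\Box W\|_{L^1H^{s_\pm-1}}.
\end{equation}
For $l<0$ this follows from Bernstein's inequality, which even gives the factor $2^{l(d-1)}$.

\subsection{Restriction to the cone}
Let $\Sc$ consist of the restrictions to $\mc C$ of elements of $\mathfrak S$. Let $\Box\Sc$ consist of the distributions $\Box V$, $V\in\Sc$, in the interior of $\mc C$. Both carry the quotient norm. We also set
\[
\Sc_0=\Sc\cap L^1_\tau H^{(d-1)/2}(\B),\qquad \mc P=\{\theta(\tau):|\theta(0)|+\|\theta'\|_{L^1(0,\infty)}+\|\theta''\|_{L^1(0,\infty)}<\infty\}.
\]
Let $\chi_n(\tau)$, $n\geq0$, be a partition of unity with uniformly bounded derivatives and $\supp\chi_n\subset I_{n-1}\cup I_n$, where $I_{-1}=\emptyset$.

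For $V\in\mathfrak S$ write $V_k=P_kV$ and $c_k=2^{kd/2}\|V_k\|_S$. By scaling and Bernstein's inequality, for $\tau\in I_n$,
\begin{equation}\label{pieces}
\begin{aligned}
\|\mb V_k(\tau)\|_{\Hc^s}&\lesssim2^{(k-n)(s-\frac d2)}c_k&&\text{if }k\geq n\text{ and }s\geq1,\\
\|\mb V_k(\tau)-(V_k(0,0),0)\|_{C^l(\overline\B)}&\lesssim_l2^{k-n}c_k&&\text{if }k<n.
\end{aligned}
\end{equation}

\begin{lem}\label{basic}
\begin{enumerate}
\item The state of $V\in\Sc$ is continuous and bounded in $\Bc_1(\B)$, and it tends to zero if $V\in\Sc_0$. The space $\Sc_0$ is an ideal of $\Sc$.
\item $\mc P\subset\Sc$.
\item Every $V\in\Sc$ can be written as $V^0+g$ with $g\in\mc P$, $g(0)=g'(0)=0$, and $\|V^0\|_{\Sc_0}+\|g\|_{\mc P}\lesssim\|V\|_\Sc$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{pieces}, $\mb V_k(\tau)$ is $O(c_k)$ in $\Bc_1(\B)$ and converges to $(V_k(0,0),0)$. So $\mb V(\tau)\to(V(0,0),0)$, and this limit vanishes if $V\in\Sc_0$. The ideal property holds because $B^{d/2}_{2,1}$ multiplies $H^{(d-1)/2}$.

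(2) Write $\theta=\theta(0)+\sum_n\theta_n$ with $\theta_n'=\chi_n\theta'$ and $\theta_n(0)=0$. As a function of $t$, continue $\theta_n$ by a constant for $t\geq0$ and linearly for $t<-1$. Let $\phi\in C_c^\infty$ equal $1$ for $|t|,|x|\leq2$. Then $\theta_n=\phi(2^nt,2^nx)\theta_n$ on $\mc C$. By scaling and \eqref{cpt}, the $\mathfrak S$ norm of this product is $\lesssim\|\theta'\|_{W^{1,1}(I_{n-1}\cup I_n)}$. Constants are treated in the same way.

(3) Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\log2,\infty)$. Put $g=\sum_k\chi(\tau-k_+\log2)V_k(0,0)$, where $k_+=\max\{k,0\}$. By \eqref{pieces}, the $k$-th term of $V-g$ is $O(2^{-|k_+-n|/2}c_k)$ in $H^{(d-1)/2}$ on $I_n$.
\end{proof}

\begin{lem}\label{glue}
Let $k\geq0$ and $b\in\ell^2$. Suppose that $\mb v\in C([0,\infty),\Hc^{s_+})$ and that, for both signs and all $n$,
\[
\|\mb v\|_{L^\infty(I_n)\Hc^{s_\pm}}+\|t^2\Box v\|_{L^1(I_n)H^{s_\pm-1}}\leq2^{\pm\sigma(k-n)}b_n.
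\]
Then $\|v\|_{\Sc_0}\lesssim\|b\|_{\ell^2}$.
\end{lem}

\begin{proof}
Extend $t^2\Box(\chi_nv)$ at each time to a function of $y$ with support in a fixed ball, and solve the wave equation forward with the corresponding source and zero data. For $n=0$, use an extension of $v[-1]$ as data and continue as a free wave to $t<-1$. By finite speed of propagation the result equals $\chi_nv$ on $\mc C$. Multiply it by a cutoff in time that equals $1$ on $\supp\chi_n$ and is supported where $-t\simeq2^{-n}$. Call the product $v_n$.

The function $v_n(2^{-n}.)$ is supported in a fixed compact set. By the energy inequality, its d'Alembertian is $O(2^{\pm\sigma(k-n)}(b_{n-1}+b_n))$ in $L^1H^{s_\pm-1}$. Thus \eqref{cpt}, with the better sign, gives
\[
2^{ld/2}\|P_lv_n\|_S\lesssim2^{-\sigma|l-k|}(b_{n-1}+b_n).
\]
We sum over $n$ by \eqref{sq} and then over $l$. Finally, $\|v\|_{L^1H^{(d-1)/2}}\lesssim\sum_n2^{-\sigma|k-n|}b_n\lesssim\|b\|_{\ell^2}$.
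\end{proof}

\subsection{A weighted estimate for boosts}

\begin{lem}\label{boost}
Every free wave $W$ with data in $\dot H^1\times L^2(\R^d)$ satisfies
\[
\int_{\mc C}\frac{|K_iW|^2}{|t|^3(1-|y|)^{1/2}}\,dx\,dt\lesssim\|W[0]\|_{\dot H^1\times L^2}^2,\qquad 1\leq i\leq d.
\]
\end{lem}

\begin{proof}
Decompose the data at $t=0$ by a smooth partition of unity into pieces supported in $|x|\simeq2^{-l}$, $l\in\mathbb Z$. Let $W^l$ be the corresponding free waves and $e_l$ their energy norms. By Hardy's inequality, $\sum e_l^2\lesssim\|W[0]\|_{\dot H^1\times L^2}^2$. Let $A_{n,j,l}$ be the $L^2$ norm of $|t|^{-3/2}K_iW^l$ on $\{\tau\in I_n,\ 0\leq1-|y|\leq2^{-j}\}$. It vanishes for $n>l+C$ by finite speed of propagation.

The function $K_iW^l$ is a free wave with data $(x_i\partial_tW^l,\operatorname{div}(x_i\nabla W^l))$ at $t=0$. These have norm $O(2^{-l}e_l)$ in $L^2\times\dot H^{-1}$. Hence $A_{n,j,l}\lesssim2^{n-l}e_l$.

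On the other hand, with $\hat x=x/|x|$ and $\varrho=|t|-|x|$,
\[
K_i=-|t|(\partial_i-\hat x_i\partial_t)-\varrho\,\hat x_i\partial_t .
\]
The energy flux bounds the integral of $|(\partial_i-\hat x_i\partial_t)W^l|^2$ over each cone $\varrho=\text{const}$ by a multiple of $e_l^2$. We integrate over $0\leq\varrho\lesssim2^{-j-n}$ and use energy conservation for the second term. This gives $A_{n,j,l}\lesssim2^{-j/2}e_l$.

The square root of the contribution of $I_n$ to the integral is therefore bounded by a multiple of
\[
\sum_{l\geq n-C}\sum_{j\geq0}2^{j/4}\min\{2^{n-l},2^{-j/2}\}e_l\lesssim\sum_{l\geq n-C}2^{(n-l)/2}e_l ,
\]
and Young's inequality finishes the proof.
\end{proof}

\begin{lem}\label{source}
Let $V\in\mathfrak S$, $k\in\mathbb Z$, $a\in C^d(\overline\B)$, and $h=a(y)K_iV_k$. There is a sequence $b$ with $\|b\|_{\ell^2}\lesssim\|a\|_{C^d}c_k$ such that
\[
\int_{I_n}[h(\tau)]_{s_\pm}d\tau\leq2^{\pm\sigma(k_+-n)}b_n .
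\]
\end{lem}

\begin{proof}
Normalize $\|a\|_{C^d}=c_k=1$. For $n>k$, \eqref{pieces} gives $[h]_{s_\pm}\lesssim2^{k-n}$, which suffices.

For $0\leq n\leq k$ put $\lambda=2^{k-n}$ and $J=k-n+1$. By transference, Lemma \ref{boost} applies to $\partial_x^\alpha V_k$ for $|\alpha|\leq d$. After rescaling we obtain, for $j\leq J$,
\[
\|\partial_y^\alpha K_iV_k\|_{L^2(I_n\times\{1-|y|\lesssim2^{-j}\})}\lesssim2^{-j/4}\lambda^{|\alpha|+1-\frac d2}b_n,\qquad\sum_nb_n^2\lesssim1.
\]
Here the commutator $[\partial_x^\alpha,K_i]=\alpha_i\partial_x^{\alpha-e_i}\partial_t$ contributes $O(\lambda^{|\alpha|-d/2})$, which we absorbed by adding $\lambda^{-3/4}$ to $b_n$.

Choose a partition of unity $1=\sum_{j=1}^J\psi_j$ on $\overline\B$ with $|\partial^\alpha\psi_j|\lesssim2^{j|\alpha|}$ and $1-|y|\lesssim2^{-j}$ on $\supp\psi_j$. For $j<J$ we also require $1-|y|\geq2^{-j}$ on $\supp\psi_j$. Since $2^j\lesssim\lambda$,
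\[
\|\psi_jh\|_{L^2(I_n)H^l}\lesssim2^{-j/4}\lambda^{l+1-\frac d2}b_n
\]
for $l=0$ and $l=d$, hence for all real $l$ in between. In the definition of $[h]_{s_\pm}$ take $g_j=\psi_jh$ for $j<J$ and $g_J'=\psi_Jh$. The total is
\[
\lesssim\Big(\sum_j2^{-j/8}\lambda^{\pm\sigma}+2^{-J}\lambda^{1/2}\Big)b_n\lesssim\lambda^{\pm\sigma}b_n.\qedhere
\]
\end{proof}

\section{The linearized equation in the critical space}

Fix $\rho\in C_c^\infty(0,\log2)$ with $\int\rho=1$, and write $(\rho\star\Theta)(\tau)=\int\rho(\tau')\Theta(\tau+\tau')d\tau'$.

\begin{prop}\label{resp}
Let either $h\in L^1_\tau H^{(d-1)/2}$, or $h=a(y)K_iV$ with $a\in C^d(\overline\B)$ and $V\in\Sc$. Then there are $\theta\in\mc P$ and $v\in\Sc_0$ such that $w=\theta(\tau)Z+v$ satisfies
\[
\mc Lw=t^{-2}h,\qquad\mb w(0)\in\operatorname{span}\{\mb Y_\mu\}.
\]
Their norms are bounded by a multiple of $\|h\|_{L^1H^{(d-1)/2}}$ or $\|a\|_{C^d}\|V\|_\Sc$, respectively.
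\end{prop}

\begin{proof}
In the first case decompose $h=\sum_k1_{I_k}h$, and in the second case use Lemma \ref{source}. It then suffices to assume that
\[
\int_{I_n}[h]_{s_\pm}d\tau\leq2^{\pm\sigma(k-n)}b_n
\]
for some $k\geq0$, and to prove a bound by $\|b\|_{\ell^2}$. With $\mb h=(0,h)$, set
\[
\mb w(\tau)=\int_0^\tau\mb S(\tau-\tau')\mb h(\tau')d\tau'-\int_0^\infty e^{\tau-\tau'}\mb P_1\mb h(\tau')d\tau'=\Theta(\tau)\mb Z+\mb r(\tau),
\]
where $\Theta(0)=0$, $\Theta'\mb Z=\mb P_0\mb h$, and
\[
\mb r(\tau)=\int_0^\tau\mb R(\tau-\tau')\mb h(\tau')d\tau'-\int_\tau^\infty e^{\tau-\tau'}\mb P_1\mb h(\tau')d\tau' .
\]
By Lemma \ref{exit},
\[
|\Theta'|\lesssim[h]_{s_\pm},\qquad\|\mb r(\tau)\|_{\Hc^{s_\pm}}\lesssim\int_0^\infty e^{-2\sigma|\tau-\tau'|}[h(\tau')]_{s_\pm}d\tau' .
\]
Let $\theta=\rho\star\Theta$. Then $|\theta-\Theta|+|\theta'|+|\theta''|\lesssim\int_\tau^{\tau+\log2}|\Theta'|$. In particular, $\|\theta\|_{\mc P}\lesssim\sum_n2^{-\sigma|k-n|}b_n$. The function $v=w-\theta Z$ satisfies
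\[
\mb v=\mb r+(\Theta-\theta)\mb Z-(0,\theta'Z),\qquad t^2\Box v=h-\Big(\sum_ia_iK_i+a_0\Big)v-t^2\mc L(\theta Z).
\]
Since $\mc LZ_a=0$, the last term is linear in $\theta'$ and $\theta''$ with smooth coefficients. So $v$ satisfies the hypothesis of Lemma \ref{glue} with $b_n$ replaced by $C\sum_{n'}2^{-\sigma|n-n'|}b_{n'}$.
\end{proof}

Applied to $\Box$ and combined with $\mc P\subset\Sc$, the proposition shows that
\begin{equation}\label{inN}
t^{-2}h\in\Box\Sc\quad\text{for both kinds of }h,\text{ with the same bounds.}
\end{equation}

Next we allow coefficients that depend on $y$. For $E\in\{\Sc,\Sc_0,\Box\Sc\}$, consider the sums $\sum_ja_j(y)V_j$ with $\sum_j\|a_j\|_{C^{d+2}(\overline\B)}\|V_j\|_E<\infty$, normed by the infimum of this quantity. We call the resulting Banach spaces $\mc A$, $\mc X$, and $\mc N$, respectively, and put
\[
\mc M=\mc N+t^{-2}L^\infty_\tau B^{d/2}_{2,1}(\B).
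\]
Elements of $\mc A$ are continuous and have first derivatives in $L^d_{\rm loc}$. Distributions in $\mc M$ act on compactly supported functions of this kind. Products of the two are therefore defined by duality, and they agree with pointwise products where those exist.

\begin{lem}\label{alg}
The space $\mc A$ is a unital Banach algebra, and $\mc X,\mc N,\mc M$ are modules over it. Moreover, with the corresponding bounds,
\[
\mc X\cdot\mc M\subset\mc N,\qquad\Box\mc X\subset\mc N,\qquad Q(\mc A,\mc A)\subset\mc M,\qquad Q(\mc A,\mc X)\subset\mc N.
\]
\end{lem}

\begin{proof}
The first sentence follows from Theorem \ref{CH} and Lemma \ref{basic}. The first inclusion follows from it and \eqref{inN}, since $\mc X\subset L^1H^{(d-1)/2}$. By \eqref{QK},
\begin{equation}\label{leib}
\Box(aV)=a\Box V+2t^{-2}\sum_i\partial_ia\,K_iV+V\Box a,
\end{equation}
and $t^2\Box a$ is a $C^d$ function of $y$. With \eqref{inN} this gives $\Box\mc A\subset\mc M$ and $\Box\mc X\subset\mc N$. Now use $2Q(f,g)=\Box(fg)-f\Box g-g\Box f$.
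\end{proof}

From here on $\mc L$ is the linearized operator. Let $\mc W=\{\theta(\tau)Z+v:\theta\in\mc P,\ v\in\mc X\}$, with the quotient norm.

\begin{prop}\label{iso}
The map $(\zeta,w)\mapsto(\mc Lw,\mb w(0)+\zeta\mb Y)$ is an isomorphism from $\R^{1+d}\times\mc W$ onto $\mc N\times\Bc_1(\B)$.
\end{prop}

\begin{proof}
The map is bounded by Lemma \ref{alg}, \eqref{QK}, and \eqref{inN}. If $(\zeta,w)$ is in its kernel, then $w=-\zeta Y$ by uniqueness in the energy class. Since $w$ is bounded, $\zeta=0$ and $w=0$.

For surjectivity, consider first a source $a\Box V$, and write $V=V^0+g$ as in Lemma \ref{basic}. By \eqref{leib}, the difference $a\Box V-\mc L(aV^0)$ is a sum of sources covered by Proposition \ref{resp}. So there is a $w\in\mc W$ with
\[
\mc Lw=a\Box V,\qquad\|w\|_{\mc W}\lesssim\|a\|_{C^{d+2}}\|V\|_\Sc.
\]
By summation, every element of $\mc N$ is of the form $\mc Lw$.

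Now let $\mb f\in\Bc_1(\B)$. Apply the same construction with $a=1$ to a free wave $V$ whose data extend $\mb f$. Since $g(0)=g'(0)=0$, it yields $w\in\mc W$ with $\mc Lw=0$ and $\mb w(0)-\mb f\in\operatorname{span}\{\mb Y_\mu\}$. Thus the map is onto, and the open mapping theorem applies.
\end{proof}

\section{Nonlinear theory and fixed point arguments}

For small $\zeta\in\R^{1+d}$ let $u_*^\zeta(t,x)=u_*((t,x)-\zeta)$ be the translate that blows up at $\zeta$.

\begin{prop}\label{nonlin}
There is an analytic map $\mb f\mapsto(\zeta,\theta,v)$ from a neighborhood of $0$ in $\Bc_1(\B)$ to $\R^{1+d}\times\mc P\times\mc X$, vanishing at $0$, such that $u=u_{\theta(\tau)}+v$ satisfies
\[
\mc E(u)=0\ \text{ in }\mc C,\qquad u[-1]=u_*^\zeta[-1]+\mb f .
\]
Furthermore, $\theta(\infty)=z(\mb f)+O(\|\mb f\|_{\Bc_1}^2)$, where $z$ is bounded and linear, and $z(\mb f)\mb Z=\mb P_0\mb f$ for smooth $\mb f$.
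\end{prop}

\begin{proof}
We first split elements of $\mc W$ linearly. Choose a bounded linear map $\Pi:L^2(\B)\to\R^m$ with $\Pi(\xi Z)=\xi$, and put
\[
\theta(w)=\rho\star\Pi w,\qquad v(w)=w-\theta(w)Z.
\]
If $w=\theta_0Z+v_0$, then $\theta(w)-\theta_0=(\rho\star\theta_0-\theta_0)+\rho\star\Pi v_0$ lies in $W^{2,1}(0,\infty)\subset\mc P\cap\Sc_0$. Hence $w\mapsto(\theta(w),v(w))$ is bounded from $\mc W$ to $\mc P\times\mc X$.

Expanding $u_\theta(y)$ in powers of $\theta$ and using $\mc P\subset\Sc$, we see that $\theta\mapsto\bar u=u_{\theta(\tau)}$ is analytic from a neighborhood of $0$ in $\mc P$ to $\mc A$. For constant $\theta$ we have $\mc E(u_\theta)=0$. So every term of $t^2\mc E(\bar u)$ contains a factor $\theta'$ or $\theta''$, and $t^2\mc E(\bar u)$ is an analytic function of $\theta$ with values in $L^1H^{(d-1)/2}$. By \eqref{inN}, $\mc E(\bar u)$ is analytic with values in $\mc N$.

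Since $1+|u_*|^2$ is invertible in $\mc A$, the map $\Gamma$ is analytic near $u_*$ in $\mc A$. We have
\[
\mc E(\bar u+v)-\mc E(\bar u)=\Box v+\Gamma(\bar u+v)Q(2\bar u+v,v)+\Big(\int_0^1d\Gamma(\bar u+\vartheta v)v\,d\vartheta\Big)Q(\bar u,\bar u).
\]
By Lemma \ref{alg}, this is an analytic function of $(\bar u,v)\in\mc A\times\mc X$ with values in $\mc N$. Consequently,
\[
(\zeta,w)\mapsto\big(\mc E(u),\,u[-1]-u_*^\zeta[-1]\big),\qquad u=u_{\theta(w)}+v(w),
\]
is analytic near $0$ from $\R^{1+d}\times\mc W$ to $\mc N\times\Bc_1(\B)$. It vanishes at $0$, and its derivative there is the isomorphism of Proposition \ref{iso}. The inverse function theorem gives the first claim.

To first order in $\mb f$, the function $w$ is the bounded solution of $\mc Lw=0$ with data $\mb f-\zeta\mb Y$. Its state converges to $\theta(w)(\infty)\mb Z$ by Lemma \ref{basic}. For smooth $\mb f$ it converges to $\mb P_0\mb f$ by Lemma \ref{crude}. This proves the second claim.
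\end{proof}

\subsection{Persistence of regularity}
We use Tao's theorem \cite{Tao}: data on $\R^d$ for which $F$ is constant and $G$ vanishes outside a compact set, and which are sufficiently small in $\dot H^{d/2}\times\dot H^{d/2-1}$, have a global smooth solution.

\begin{lem}\label{cont}
Let $t_1<0$ and let $u$ be a smooth solution of $\mc E(u)=0$ on $\mc C\cap\{t<t_1\}$. Suppose that its states form a relatively compact subset of $(H^{d/2}\cap C^0)\times H^{d/2-1}(\overline\B)$. Then $\Psi(u)$ extends as a smooth wave map beyond $t_1$ in $\mc C$.
\end{lem}

\begin{proof}
Extend the pairs $u[t]$ to smooth pairs $(f,g)$ on $\R^d$ that form a relatively compact set in the same topology. Let $\chi\in C_c^\infty$ equal $1$ on $\B$, and put $\chi_R=\chi((.-x_0)/R)$. Then
\[
\big(\chi_R(f-f(x_0)),\chi_Rg\big)\to0\quad\text{in }(\dot H^{d/2}\cap L^\infty)\times\dot H^{d/2-1}\quad\text{as }R\to0,
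\]
uniformly in $x_0$ and $t$. Indeed, these operators are uniformly bounded by scaling, and the convergence is clear for a fixed test function. For a fixed small $R$, Tao's theorem thus applies to the image under $\Psi$ of the data $(f(x_0)+\chi_R(f-f(x_0)),\chi_Rg)$. Take $t$ with $t_1-t<R/2$ and patch the resulting solutions together by finite speed of propagation.
\end{proof}

\begin{lem}\label{smooth}
If $\mb f$ is smooth on $\overline\B$, then the solution in Proposition \ref{nonlin} is smooth on $\mc C$.
\end{lem}

\begin{proof}
Let $U=\Psi(u)$, and let $U'$ be the smooth local solution with the same data. By Lemmas \ref{basic} and \ref{cont}, it suffices to show that $U=U'$ as long as $U'$ exists. We argue by weak--strong uniqueness, as in \cite{Str}.

On truncated cones we have $\partial u\in L^\infty L^d$ and $\Box u\in L^\infty L^{d/2}$. Since $\frac1d+\frac2d\leq1$, mollification shows that $U$ solves Eq.~\eqref{wm} and that $W=U-U'$ satisfies the energy inequality in the cone. From $U\cdot\partial_tU=U'\cdot\partial_tU'=0$ we get
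\[
\Box W\cdot\partial_tW=\big(Q(U,U)-Q(U',U')\big)W\cdot\partial_tU'-Q(U',U')\,W\cdot\partial_tW .
\]
As $|W|\leq2$, the right side is $O(|W|^2+|\partial W|^2)$. Gronwall's inequality gives $W=0$.
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{Variation of the blowup point}
For small $\zeta=(\zeta_0,\zeta')$ put $T=(1+\zeta_0)^{-1}$ and $X=-T\zeta'$. The map
\begin{equation}\label{change}
(t,x)\mapsto(T+Tt,X+Tx)
\end{equation}
sends $\mc C$ onto $\mc C_{T,X}$ and pulls $U_*$ back to $\Psi(u_*^\zeta)$.

\begin{proof}[Proof of Theorem \ref{main}]
In the chart, the data differ from those of $U_*$ by a pair $(f,g)$ of size $O(\delta/M)$ in $\Bc_1(\B_{1+\delta})$. For $|\zeta|\leq\delta/8$, their pull-back under \eqref{change} is
\[
u_*^\zeta[-1]+\mb f_\zeta,\qquad \mb f_\zeta=(f,Tg)(X+T\,.).
\]
The map $\zeta\mapsto\mb f_\zeta\in\Bc_1(\B)$ is continuous and of size $O(\delta/M)$. Assign to $\zeta$ the translation parameter that Proposition \ref{nonlin} associates with $\mb f_\zeta$. For large $M$ this is a continuous self-map of $\{|\zeta|\leq\delta/8\}$, so it has a fixed point by Brouwer's theorem. For this $\zeta$ we obtain a solution with the prescribed data. It is smooth by Lemma \ref{smooth}, and smooth solutions are unique.

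In the variables of $\mc C$, both $\|\theta\|_{\mc P}$ and the $\mc X$ norm of
\[
U-F_{\theta(\tau)}=\Psi(u_{\theta(\tau)}+v)-\Psi(u_{\theta(\tau)})
\]
are $O(\delta/M)$. The statements in $\Bc_1(\B)$, with $\theta_\infty=\theta(\infty)$, follow from Lemma \ref{basic}.

For the Strichartz estimate it suffices to bound $\nabla_x(aV)=a\nabla V+|t|^{-1}(\nabla a)V$ for $V\in\Sc_0$. The stated pairs $(p,r)$ are wave admissible, so the first term is controlled by the free Strichartz estimates \cite{KT} and transference. The norm of the second term is bounded by $\|a\|_{C^1}\|V\|_{L^p_\tau L^r_y}$. This is controlled because $r\leq2d$ and $V\in L^\infty\cap L^1_\tau L^{2d}_y$, by the embedding $H^{(d-1)/2}\subset L^{2d}$. Increasing $M$ completes the proof.
\end{proof}

\subsection{Drift of the parameters}
Let $\langle.,.\rangle$ be the metric of the sphere at $u_*$. For $t<0$ let $E(t,.)$ be the convolution kernel of $\sin(|t||\nabla|)/|\nabla|$. The distribution $E$ is supported in $\{|x|\leq|t|\}$, is homogeneous of degree $1-d$, and satisfies $\Box E=K_iE=0$. Smooth free waves obey
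\begin{equation}\label{kirch}
V(0,0)=\int(E\,\partial_tV-\partial_tE\,V)(-1,x)\,dx.
\end{equation}
For smooth $\mb f=w[-1]$ define
\[
\ell_a(\mb f)=\int\Big(E\big(\langle Z_a,D_tw\rangle-\langle D_tZ_a,w\rangle\big)-\partial_tE\,\langle Z_a,w\rangle\Big)(-1,x)\,dx .
\]
Since $E(-1,.)\in H^{-(d-1)/2}$ and $\partial_tE(-1,.)\in H^{-(d+1)/2}$ are supported in $\overline\B$, the functional $\ell_a$ is bounded on $\Hc^{(d+1)/2}$.

\begin{lem}\label{dual}
We have $\ell_a=\ell_a\mb P_0$. Let $V$ be a real radial free wave with Schwartz data, Fourier support in an annulus, and $V(0,0)=1$. Put $V^k=V(2^k.)$. Then
\[
\lim_{k\to\infty}\ell_a\big(Z_b\,V^k[-1]\big)=H_{ab}:=\frac1{|\mathbb S^{d-1}|}\int_{\mathbb S^{d-1}}\langle Z_a,Z_b\rangle,
\]
and the matrix $H$ is positive definite.
\end{lem}

\begin{proof}
Let $w$ be a smooth solution of $\mc Lw=0$. Since the potential of the Jacobi operator is symmetric, the current $J_\mu=\langle Z_a,D_\mu w\rangle-\langle D_\mu Z_a,w\rangle$ is divergence free. Hence
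\[
\partial^\mu\big(EJ_\mu-\partial_\mu E\,\langle Z_a,w\rangle\big)=-2\,\partial^\mu E\,\langle D_\mu Z_a,w\rangle .
\]
Both $Z_a$ and $u_*$ depend only on $y$, so $D_\mu Z_a=\sum_i(\partial_\mu y_i)W_i(y)$ with smooth $W_i$. The right side therefore vanishes by \eqref{QK} and $K_iE=0$. The integral defining $\ell_a$ is thus conserved in $t$, and by homogeneity $\ell_a\mb S(\tau)=\ell_a$. Letting $\tau\to\infty$ and using Lemma \ref{crude}, we find $\ell_a\mb P_1=0$ and $\ell_a=\ell_a\mb P_0$.

With $\eta=\langle Z_a,Z_b\rangle$ and a smooth function $\eta_1$,
\[
\ell_a(Z_bV^k[-1])=\int\Big(\eta\,(E\,\partial_tV^k-\partial_tE\,V^k)+\eta_1EV^k\Big)(-1,x)\,dx .
\]
As $E$ and $V^k$ are radial, we may replace $\eta$ by its spherical mean, which equals $H_{ab}+(1-|x|^2)\eta_2$ with $\eta_2$ smooth. The constant contributes $H_{ab}$ by \eqref{kirch}. Moreover,
\[
(1+\Delta_\xi)\frac{\sin|\xi|}{|\xi|}=O(|\xi|^{-2}),\qquad(1+\Delta_\xi)\cos|\xi|=O(|\xi|^{-1}).
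\]
So at $t=-1$ we have $(1-|x|^2)E\in H^{-(d-3)/2}$ and $(1-|x|^2)\partial_tE\in H^{-(d-1)/2}$. Since $V^k[-1]$ is $O(2^{-k/2})$ in $H^{(d-1)/2}\times H^{(d-3)/2}$, the remaining terms tend to zero.

Finally, suppose that the function \eqref{modes} vanishes on $|y|=1$. Its odd part gives $\Omega=0$. Its normal component is then $(1+|u_*|^2)\gamma\cdot y$, so $\gamma=0$, and hence $\beta=0$. Thus $H$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
For $\xi\in\R^m$ put
\[
\mb f_N(\xi)=\frac1N\sum_{k=N+1}^{2N}(\xi Z)\,V^k[-1].
\]
The $Z_a$ are polynomials, and $V^k[-1]$ has frequency $2^k$ and critical norm $O(1)$. Hence
\begin{equation}\label{fN}
\|\mb f_N(\xi)\|_{\Bc_q(\B_3)}\lesssim N^{\frac1q-1}|\xi|,\qquad1\leq q\leq\infty.
\end{equation}
The first component also tends to zero uniformly on $\B_3$, because $\|V^k(-1,.)\|_{L^\infty}\lesssim2^{-k(d-1)/2}$ by the dispersive estimate.

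By Lemma \ref{dual}, $\sum_b\ell_a(\mb Z_b)z_b(\mb f_N(\xi))\to(H\xi)_a$. Since $H$ is invertible, so is the matrix $(\ell_a(\mb Z_b))$, and the linear maps $\xi\mapsto z(\mb f_N(\xi))$ converge to an invertible map. By Proposition \ref{nonlin} and \eqref{fN} with $q=1$, the final parameter for the perturbation $\mb f_N(\xi)$ is
\[
z(\mb f_N(\xi))+O(|\xi|^2),
\]
uniformly in $N$. If $\varepsilon_0$ is small, $|\theta|\leq\varepsilon_0$, and $N$ is large, Brouwer's theorem provides $\xi_N=O(\varepsilon_0)$ for which this parameter equals $\theta$.

The corresponding solution is smooth by Lemma \ref{smooth} and has data $u_*^{\zeta_N}[-1]+\mb f_N(\xi_N)$, with $\zeta_N=O(\varepsilon_0)$. Transport it by \eqref{change} with $\zeta=\zeta_N$, and apply $\Psi$. This gives (2). The data are now, in the chart, those of $U_*$ plus a translate and dilate of $\mb f_N(\xi_N)$. So (1) follows from \eqref{fN} and the uniform convergence.

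For the last assertion fix $\theta\neq0$, and suppose that the weakened statement holds for some $q>1$. Let $\delta\ll|\theta|$. For large $N$ the statement gives a point $(T,X)$ within $\delta$ of $(1,0)$ such that, in $\mc C_{T,X}$, the rescaled solution stays $O(\delta)$-close to $F_0$ in $L^2(\B)$. In $\mc C_{T_N,X_N}$ it stays $O(\varepsilon_0)$-close to $F_0$, by construction.

Suppose that $\mathsf d=|T-T_N|+|X-X_N|>0$. At time $t=\min\{T,T_N\}-2\mathsf d$, both cones contain $\B_{\mathsf d}(X)$, and their sections have radii in $[2\mathsf d,3\mathsf d]$. By scaling, compactness, and the injectivity of $F_0$, the functions $F_0(\frac{x-X}{T-t})$ and $F_0(\frac{x-X_N}{T_N-t})$ differ on this ball, in the $L^2$ average, by at least a positive constant depending only on $d$. Both are $O(\varepsilon_0)$-close to $U_N(t,.)$ there, which is impossible for small $\varepsilon_0$. Hence $(T,X)=(T_N,X_N)$, and (2) gives $\|F_\theta-F_0\|_{L^2(\B)}\lesssim\delta$. As the $Z_a$ are linearly independent, this contradicts $\delta\ll|\theta|$.
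\end{proof}

\subsection{Corotational data}
Let $\nu=d+2$ and $s=\frac d2$. For $U=\Exp(x\Phi)$ with $\Phi$ radial, Eq.~\eqref{wm} becomes the radial equation
\[
\Box\Phi=N(\Phi):=(d-1)\frac{2|x|\Phi-\sin(2|x|\Phi)}{2|x|^3}\qquad\text{on }\R^{1+\nu}.
\]
On the cone with tip at the origin we write
\[
(|t|\Phi,t^2\partial_t\Phi)=\boldsymbol\varphi_*+\boldsymbol\varphi(\tau),
\]
where $\boldsymbol\varphi_*$ comes from $u_*$, and we denote the first components by $\varphi_*$ and $\varphi$. From now on $N$ is evaluated with $|y|$ in place of $|x|$. The perturbation solves the free equation with source $(0,N'(\varphi_*)\varphi+\mc R(\varphi))$, where
\[
\mc R(\varphi)=N(\varphi_*+\varphi)-N(\varphi_*)-N'(\varphi_*)\varphi
\]
and $N'(\varphi_*)$ is smooth.

Bochner's formula for the Fourier transform shows that, for $s'\geq0$, the map $\varphi\mapsto y\varphi$ is an isomorphism from radial $H^{s'}(\R^\nu)$ onto the $O(d)$-equivariant vector fields in $H^{s'}(\R^d)$. The same holds on balls, by averaging extensions over the orthogonal group. We also use the radial Sobolev inequality \cite{CO}
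\begin{equation}\label{strauss}
\||y|\varphi\|_{L^\infty}\lesssim\|\varphi\|_{H^s(\B^\nu)}.
\end{equation}

The substitution $w=\frac12(1+|u_*|^2)y\varphi$ conjugates the linearized flow $\mb S^c$ of $\boldsymbol\varphi$ to the equivariant part of $\mb S$. The projections $\mb P_0$ and $\mb P_1$ commute with the action of $O(d)$. No nonzero function \eqref{modes} is equivariant, and the equivariant combinations of the $Y_\mu$ are the multiples of $Y_0$. Lemma \ref{crude} therefore gives
\begin{equation}\label{Sc}
\mb S^c(\tau)=e^\tau\mb P+O(e^{-\omega\tau})\qquad\text{on radial }\Hc^{s+1/2}(\B^\nu).
\end{equation}
Here $\mb P$ has rank one. Its range is spanned by the derivative $\mb g$ of the data of $u_*^{(\zeta_0,0)}$ with respect to $\zeta_0$ at $0$, written in the present variables.

Let $\mc Y$ be the space of radial $\boldsymbol\varphi\in C([0,\infty),\Hc^s(\B^\nu))$ that tend to zero at infinity and satisfy $\varphi\in L^2_\tau(L^{2\nu}\cap H^{s-1/2})$. For $d\geq4$ we also require $\varphi\in L^2_\tau W^{1,2\nu/3}$.

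\begin{lem}\label{corlin}
For radial $\mb f\in\Hc^s(\B^\nu)$ and $h\in L^1_\tau H^{s-1}(\B^\nu)$ there are $c\in\R$ and $\boldsymbol\varphi\in\mc Y$, depending linearly and boundedly on $(\mb f,h)$, such that $\boldsymbol\varphi$ solves the linearized equation with source $(0,h)$ and data $\mb f+c\,\mb g$.
\end{lem}

\begin{proof}
We first show that the free solution $\boldsymbol\varphi^0$ with data $\mb f$ and source $(0,h)$ is bounded in $\mc Y$. By Minkowski's inequality we may take $h=0$, and we extend the data to $\R^\nu$. The $\Hc^s$ bound follows from conservation of the $\dot H^s\times\dot H^{s-1}$ norm and Sobolev embedding, and the decay follows by density. The $L^2L^{2\nu}$ and $L^2W^{1,2\nu/3}$ bounds are the Strichartz estimates \cite{KT} after rescaling. The first pair is admissible for $\nu\geq5$ and the second for $\nu\geq6$. Finally, let $c_k$ be the critical norm of the piece of frequency $2^k$. By scaling and Bernstein's inequality, this piece is $O(2^{-|k-n|/2}c_k)$ in $H^{s-1/2}(\B^\nu)$ on $I_n$. Young's inequality gives the $L^2H^{s-1/2}$ bound.

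It follows that $\mb k=(0,N'(\varphi_*)\varphi^0)\in L^2_\tau\Hc^{s+1/2}$. By \eqref{Sc},
\[
\boldsymbol\varphi^1(\tau)=\int_0^\tau\big(\mb S^c(\tau-\tau')-e^{\tau-\tau'}\mb P\big)\mb k(\tau')d\tau'-\int_\tau^\infty e^{\tau-\tau'}\mb P\mb k(\tau')d\tau'
\]
is continuous, square integrable, and vanishing at infinity with values in $\Hc^{s+1/2}$. Since $H^{s+1/2}(\B^\nu)\subset L^{2\nu}\cap W^{1,2\nu/3}$, it belongs to $\mc Y$. Take $\boldsymbol\varphi=\boldsymbol\varphi^0+\boldsymbol\varphi^1$.
\end{proof}

\begin{lem}\label{cornl}
On the unit ball of $\mc Y$,
\[
\|\mc R(\varphi)-\mc R(\tilde\varphi)\|_{L^1H^{s-1}}\lesssim(\|\boldsymbol\varphi\|_{\mc Y}+\|\tilde{\boldsymbol\varphi}\|_{\mc Y})\|\boldsymbol\varphi-\tilde{\boldsymbol\varphi}\|_{\mc Y}.
\]
\end{lem}

\begin{proof}
We have $N''(\varphi)=2(d-1)\sin(2|y|\varphi)/|y|=\varphi\,\kappa(|y\varphi|^2)$ with an entire function $\kappa$. So $\mc R(\varphi)-\mc R(\tilde\varphi)$ is an average of terms
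\[
(\varphi-\tilde\varphi)\,\varphi_1\,(\varphi_*+\varphi_2)\,\kappa\big(|y(\varphi_*+\varphi_2)|^2\big),
\]
where $\varphi_1$ is a convex combination of $\varphi$ and $\tilde\varphi$, and $\varphi_2=\vartheta\varphi_1$ with $\vartheta\in[0,1]$. By \eqref{strauss}, the last factor is bounded in $H^{d/2}\cap L^\infty$ on the $d$-dimensional ball. It is thus a bounded multiplier on $H^{s-1}$ of that ball, and hence on radial $H^{s-1}(\B^\nu)$.

The fractional Leibniz rule and the embeddings $H^{s-1/2}\subset W^{s-1,2\nu/(\nu-1)}$ and $H^s\subset W^{s-1,2\nu/(\nu-2)}$ give
\begin{align*}
\|f_1f_2\|_{H^{s-1}}&\lesssim\|f_1\|_{L^{2\nu}}\|f_2\|_{H^{s-1/2}}+\|f_2\|_{L^{2\nu}}\|f_1\|_{H^{s-1/2}},\\
\|f_1f_2f_3\|_{H^{s-1}}&\lesssim\sum_i\|f_i\|_{H^s}\prod_{j\neq i}\|f_j\|_{L^{2\nu}}.
\end{align*}
Integration in $\tau$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corot}]
The first $d$ components of $F-F_0$ are equivariant, so they are $O(\delta/M)$ uniformly by \eqref{strauss}. The last component is radial, so it is $O(\delta/M)$ for $|x|\geq\frac12$ by the one-dimensional Sobolev embedding. For $|x|\leq\frac12$ the last component of $F_0$ is at least $\frac35$, and the same bound follows from $|F|=1$ and continuity. Thus $F$ avoids the south pole and $xf=\Exp^{-1}(F)$. Consequently, the data of $\Phi$ differ from those of the blowup solution by $O(\delta/M)$ in $H^s\times H^{s-1}(\B^\nu_{1+\delta})$.

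The data of $u_*^{(\zeta_0,0)}$ are $\boldsymbol\varphi_*+\zeta_0\mb g+\mb q(\zeta_0)$, where $\mb q$ is smooth and $\mb q(\zeta_0)=O(\zeta_0^2)$. For small $\mb f\in\Hc^s$, map $(\zeta_0,\boldsymbol\varphi)$ to the pair given by Lemma \ref{corlin} for the data $\mb f+\mb q(\zeta_0)$ and the source $\mc R(\varphi)$. By Lemma \ref{cornl}, this is a contraction on a small ball of $\R\times\mc Y$. Its fixed point is Lipschitz in $\mb f$ and of size $O(\|\mb f\|_{\Hc^s})$. It solves the nonlinear equation with the data of $u_*^{(\zeta_0,0)}$ perturbed by $\mb f$. Choosing $\zeta_0$ as in the proof of Theorem \ref{main}, we get a solution with the prescribed data and $\|\boldsymbol\varphi\|_{\mc Y}\lesssim\delta/M$.

This solution coincides with the smooth local solution, which is corotational. Indeed, $|N'(\Phi)|\lesssim\Phi^2$, and both solutions are locally in $L^2_tL^{2\nu}_x$. So the energy inequality, the embedding $H^1\subset L^{2\nu/(\nu-2)}$, and Gronwall's inequality apply to their difference. By \eqref{strauss} and Lemma \ref{cont}, the solution is smooth on the whole cone.

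The statements in $\Bc_2(\B)$ follow by composing with $\Exp$. If $\tilde\Phi$ is the difference between $\Phi$ and the blowup solution, then in the cone
\[
|U-U_0^{T,0}|\lesssim|x||\tilde\Phi|,\qquad|\nabla(U-U_0^{T,0})|\lesssim|x||\nabla\tilde\Phi|+|\tilde\Phi|.
\]
In polar coordinates, the two integrals in the theorem are therefore bounded by multiples of $\|\varphi\|_{L^2L^{2\nu}}^2$ and $\|\varphi\|_{L^2W^{1,2\nu/3}}^2$. For the second we use Hardy's inequality in $W^{1,2\nu/3}(\B^\nu)$. Increasing $M$ finishes the proof.
\end{proof}

\end{document}
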